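\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\id}{\mathrm{id}}

\title{A converse to the Lefschetz fixed point theorem\\ in algebraic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
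On a closed manifold of dimension at least three, the Reidemeister trace is the only obstruction to removing the fixed points of a self-map. We prove a corresponding theorem for algebraic varieties in characteristic zero. Using the bicategorical traces of Ponto and Shulman, we attach a Reidemeister trace to every motivic endomorphism of a smooth projective $\A^1$-connected variety.

If the variety is retract rational of dimension $n\ge 3$, this trace vanishes exactly when the graph of the endomorphism, taken on a Jouanolou device, can be moved off the diagonal by a polynomial homotopy. The same holds in families with at most $n-3$ parameters. The Lefschetz number alone does not suffice, even over the complex numbers, where these varieties are simply connected manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-map of a closed manifold may have Lefschetz number zero without being homotopic to a map with no fixed points. In dimension at least three, Wecken's theorem~\cite{Wecken} identifies what is missing: the fixed points can be removed exactly when the Reidemeister trace vanishes. Klein and Williams~\cite{KW}, following Hatcher and Quinn~\cite{HQ}, reproved this with parametrized spectra and extended it to families. Ponto~\cite{Ponto} recognized the obstruction as a trace in a bicategory. Ponto and Shulman~\cite{PS} then constructed such traces from indexed symmetric monoidal categories, with categories of schemes among the bases they had in view. Their construction supplies an invariant, but in each new setting it leaves open whether that invariant is complete.

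In this paper we prove that it is complete for a large class of algebraic varieties. The direct Lefschetz theorem is well developed there. In particular, Hoyois~\cite{Hoy14} gave a fixed point formula for the trace of an endomorphism in the stable motivic homotopy category, which is a Lefschetz number in the Grothendieck--Witt ring $\GW(k)$. As far as we know, neither a motivic Reidemeister trace nor a converse to this theorem has been available.

Throughout, $k$ is a field of characteristic zero. Our first theorem produces the invariant. It takes place in an indexed symmetric monoidal category of motivic spectra parametrized over motivic spaces.

\begin{thm}\label{thm:intro-dual}
Let $X$ be a smooth projective $\A^1$-connected variety, with motivic homotopy type $A$. Then $A$ is totally dualizable. Consequently, every $f\colon A\to A$ has a Reidemeister trace
\[ \rho(f)\colon \mathbb{S}\longrightarrow \Sigma^\infty_+\Lambda^fA, \]
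which refines its Lefschetz number in $\GW(k)$.
\end{thm}

Here $\Lambda^fA$ is the homotopy equalizer of $f$ and the identity. Its components play the role of Nielsen's fixed point classes.

A converse needs a setting in which maps can be deformed, and a projective variety has very few endomorphisms. The usual remedy is a \textbf{Jouanolou device}: a torsor $\nu\colon J\to X$ under a vector bundle whose total space is affine. Every quasi-projective variety has one~\cite{Jou}. Since $\nu$ is a motivic equivalence, any morphism $f\colon J\to X$ defines an endomorphism of $A$. We call $(\nu,f)\colon J\to X\times X$ its \textbf{graph}. An ordinary endomorphism of $X$ gives an example by composition with $\nu$, and it has no fixed points exactly when this graph misses the diagonal. A \textbf{polynomial homotopy} of maps $J\to Y$ is a morphism $J\times\A^1\to Y$, with ends at $0$ and $1$.

Recall that $X$ is \textbf{retract rational} if the inclusion of some dense open subset factors through an open subset of an affine space. Rational and stably rational varieties are examples. Our main theorem is the following.

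\begin{thm}\label{thm:intro-main}
Let $X$ be a smooth projective retract rational variety of dimension $n\geq3$, let $\nu\colon J\to X$ be a Jouanolou device, and let $f\colon J\to X$ be a morphism. The following are equivalent.
\begin{enumerate}
\item[(i)] $\rho(f)=0$.
\item[(ii)] The graph of $f$ is polynomially homotopic to a morphism $J\to X\times X$ that misses the diagonal.
\end{enumerate}
If $X=G/P$ is a flag variety of a split semisimple group, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $f$ is polynomially homotopic to a morphism that agrees with $\nu$ at no geometric point.
\end{enumerate}
\end{thm}

In (ii), both coordinates of the graph may move. For manifolds this makes no difference~\cite{Brooks}; for varieties we prove that only in the homogeneous case. Some hypothesis such as retract rationality is needed. For instance, the tangent bundle of an abelian variety is trivial, yet every polynomial homotopy of its diagonal is constant.

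The theorem extends to families, in the range familiar from topology. The trace is then a map of spectra parametrized over the base.

\begin{thm}\label{thm:intro-family}
With $X$ as above, let $T$ be a smooth quasi-projective variety of dimension at most $n-3$, let $J\to T\times X$ be a Jouanolou device, and let $\nu\colon J\to X$ be its second component. For $f\colon J\to X$, the fiberwise trace $\rho_T(f)$ vanishes if and only if $(\nu,f)$ is polynomially homotopic to a morphism that misses the diagonal.
\end{thm}

In topology, the Lefschetz number suffices for simply connected manifolds. That case has no counterpart here, since a smooth projective variety of positive dimension is never $\A^1$-simply connected~\cite{AM}. The difference is visible over $\mathbb{C}$. In Example~\ref{eg:quartic} we give a rational threefold with automorphisms $f_\lambda$, for $\lambda\in\mathbb{C}^\times$, all of which are continuously homotopic to maps without fixed points. The graph of $f_\lambda$ can be moved off the diagonal polynomially only when $\lambda=1$. For the identity map of any $X$ as above, we find that the only obstruction is the Euler characteristic in $\GW(k)$ (Corollary~\ref{cor:hopf}).

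Theorems~\ref{thm:intro-main} and~\ref{thm:intro-family} come from a general statement about moving a morphism off a subvariety. Call a smooth irreducible quasi-projective variety $Y$ \textbf{polynomially covered} if it is covered by open sets whose inclusions into $Y$ factor through affine spaces.

\begin{thm}\label{thm:intro-disjoin}
Let $Z\subset Y$ be a smooth closed subvariety of codimension $c\geq3$, and suppose that $Y$ and $Y\setminus Z$ are polynomially covered. Let $J\to M$ be a Jouanolou device of a smooth quasi-projective variety of dimension at most $2c-3$. A morphism $g\colon J\to Y$ is polynomially homotopic to one that misses $Z$ if and only if a twisted stable cohomotopy class $e(g)$ of $M$ vanishes.
\end{thm}

When $M$ is affine we may take $J=M$. The hypothesis on $Y$ holds for every $Z$ if $Y$ is a split flag variety or a smooth projective split toric variety.

The closest earlier results in algebraic geometry concern the linear problem of finding a nowhere vanishing section of a vector bundle on an affine variety. They are due to Murthy~\cite{Murthy}, Morel~\cite{Morel}, and Asok, Bachmann and Hopkins~\cite{ABH}, whose $\PP^1$-suspension theorem we use. The outline of our obstruction theory is that of~\cite{KW}. To return from motivic homotopy classes to morphisms we need an algebraic Oka principle. For homogeneous spaces this is due to Asok, Hoyois and Wendt~\cite{AHW1,AHW2}, but the complement of the diagonal is rarely homogeneous, so we prove the version we need. That argument uses Gromov's sprays~\cite{Gromov}, Quillen's local--global method~\cite{Quillen}, and Lindel's reduction to polynomial rings~\cite{Lindel}.

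We construct the indexed category in \S\ref{sec:spectra} and the trace in \S\ref{sec:total}. In \S\ref{sec:obstr} we solve the disjunction problem up to motivic homotopy. We state the Oka principle in \S\ref{sec:poly} and deduce the main theorems in \S\ref{sec:fixed}. The commutative algebra behind \S\ref{sec:poly} is postponed to \S\S\ref{sec:chart-proofs}--\ref{sec:homotopy-proofs}, and a reader who accepts the statements there may stop after \S\ref{sec:fixed}.

\section{Parametrized motivic spectra}\label{sec:spectra}

For a smooth $k$-scheme $V$, let $\cH(V)$ and $\SH(V)$ be the $\infty$-categories of motivic spaces and spectra over $V$, and put $\cH=\cH(k)$. We regard a motivic space as an $\A^1$-invariant Nisnevich sheaf of spaces, and connectivity refers to its homotopy sheaves. The localization functor $L$ preserves finite products, and colimits in $\cH(V)$ are universal~\cite[Prop.~3.15]{Hoy17}. Since $\SH(V)$ is obtained by formally inverting a sphere defined over $k$, we have $\SH(V)=\cH(V)\otimes_{\cH}\SH(k)$; see~\cite{Robalo}.

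\begin{defn}
For $A\in\cH$, the category of \textbf{motivic spectra parametrized over $A$} is
\[ \sC^A=\cH_{/A}\otimes_{\cH}\SH(k). \]
\end{defn}

For $f\colon A\to B$, pullback $f^*\colon\cH_{/B}\to\cH_{/A}$ is symmetric monoidal and preserves colimits. Its left adjoint $f_!$ satisfies the projection formula, and the Beck--Chevalley condition for all pullbacks in $\cH$. All of this survives the tensor product with $\SH(k)$. Passing to homotopy categories, with the fibrant objects of a model for $\cH$ as base, we obtain an indexed symmetric monoidal category with indexed homotopy coproducts preserved by $\otimes$, in the sense of~\cite[\S3]{PS}. Its fiber over the point is $\SH(k)$, and the functor $\Sigma$ of~\cite[\S4]{PS} is $\Sigma^\infty_+$. We write $1$ for any unit object and $\pi$ for any map to the point.

The functor $\pi_\sharp\colon\cH(V)\to\cH$ sends the final object to $LV$, so it lifts to an adjunction
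\[ \ell_\sharp\colon\cH(V)\rightleftarrows\cH_{/LV}\colon\ell^*,\qquad \ell^*W=\pi^*W\times_{\pi^*LV}*. \]
A section of $\ell^*W$ over $V'\to V$ is a lift of $V'\to LV$ to $W$. The functor $\ell^*$ preserves colimits and products, and $\ell_\sharp$ is $\cH$-linear. We therefore get an adjunction
\[ \ell_\sharp\colon\SH(V)\rightleftarrows\sC^{LV}\colon\ell^* \]
with $\ell^*$ symmetric monoidal and $\ell_\sharp1=1$. For smooth $q\colon V'\to V$ we have $\ell^*q^*=q^*\ell^*$, and hence $\ell_\sharp q_\sharp=q_!\ell_\sharp$. We call the objects $\ell^*M$ \textbf{local systems}.

Suppose that $V$ is $\A^1$-connected, meaning that $LV$ is connected, and choose a base point $b$ of $LV$. A map to $LV$ is \textbf{null} if it factors through $b$. Every map from a smooth scheme to $LV$ is null Nisnevich-locally.

\begin{lem}\label{lem:local}
Let $V$ be $\A^1$-connected.
\begin{enumerate}
\item[(i)] The map $\ell_\sharp(M'\otimes\ell^*M)\to\ell_\sharp M'\otimes M$ is an isomorphism. In particular, $\ell^*$ is fully faithful.
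\item[(ii)] The functor $b^*\colon\sC^{LV}\to\SH(k)$ is conservative.
\item[(iii)] The Thom spectrum $S^N\in\SH(V)$ of a vector bundle $N$ is a local system, and $\ell_\sharp S^N$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), it suffices to treat the unstable statement for $W\in\cH_{/LV}$ and a smooth $V'\to V$ such that $V'\to LV$ is null, since these $V'$ generate $\cH(V)$. Both sides are then $LV'\times b^*W$. Taking $M'=1$ shows that the counit is invertible. For (ii), the category $\sC^{LV}$ is generated under colimits by the image of the left adjoint $b_!$.

For (iii), let $N$ have rank $n$ and put $G=L\mathrm{GL}_n$. A connected sheaf is motivic if its homotopy sheaves are strongly $\A^1$-invariant~\cite[Ch.~6]{Morel}. As $\pi_0G=\Gm$, the classifying sheaf $BG$ is motivic. The group $G$ acts on the pointed space $L(\A^n/(\A^n\setminus0))$; let $W\to BG$ be the quotient. It has a connected motivic base and a motivic fiber. So $W$ is motivic, as we see by comparing the fibers of $W(V')$ and $W(V'\times\A^1)$ over $BG(V')$ locally on $V'$.

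The classifying map $V\to BG$ of $N$ factors through $LV$, and $\ell^*$ carries the pullback of $W$ to the Thom space of $N$. Thus $S^N$ is a local system, and $S^N\cong\ell^*\ell_\sharp S^N$. By (i), $\ell_\sharp S^{-N}\otimes\ell_\sharp S^N\cong\ell_\sharp1=1$.
\end{proof}

Now let $i\colon Z\to Y$ be a closed immersion of smooth varieties, of codimension $c$, with normal bundle $N$ and complement $U$. Put
\[ \cT=LY\sqcup_{LU}LY\in\cH_{/LY}, \]
pointed by the first copy of $LY$. The second copy defines a map
\[ u\colon1\longrightarrow\theta:=\Sigma^\infty\cT\qquad\text{in }\sC^{LY}, \]
which we call the \textbf{collapse map}. It is $\ell_\sharp$ applied to the map $1\to i_*1$ in $\SH(Y)$, because $i_*1$ is the cofiber of $\Sigma^\infty_+U\to1$.

Following~\cite{ABH}, write $O(S^{p,q})$ for the class of weakly $S^{p,q}$-cellular spaces. It contains $S^{p,q}\wedge V_+$ for smooth $V$, it is closed under colimits, and its members are $(p-q-1)$-connected.

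\begin{lem}\label{lem:purity}
Suppose that $Y$ is $\A^1$-connected. Then $\theta\cong i_!\ell_\sharp S^N$, and the composite $i_!1\to1\to\theta$ is $i_!$ of the map induced by the zero section. The fiber $b^*\cT$ lies in $O(S^{2c,c})$.
\end{lem}

\begin{proof}
For a smooth scheme $V$ mapping to $Y$ and a closed subset $V_0$, let $[V,V_0]$ be the cofiber of $L(V\setminus V_0)_+\to LV_+$ among pointed spaces over $LY$. Thus $\cT=[Y,Z]$. The deformation $\mathcal D\to Y\times\A^1$ to the normal bundle gives maps
\[ [Y,Z]\longrightarrow[\mathcal D,Z\times\A^1]\longleftarrow[N,Z]=i_!\ell_\sharp\Th(N). \]
We can base change this diagram to any \'etale $V\to Y$. The original is the colimit of these base changes over any Nisnevich covering sieve. Take the sieve on which $V\to LY$ is null and $N$ is trivial. For such $V$, the two maps are $b_!$ of the purity equivalences of~\cite[\S3, Thm.~2.23]{MV}. So the original maps are equivalences. The subscheme $Z\times\A^1\subset\mathcal D$ gives the statement about the zero section.

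Finally, $b^*\cT$ is a colimit of the spaces $(\Omega LY)_+\wedge S^{2c,c}\wedge(V\times_YZ)_+$, each of which lies in $O(S^{2c,c})$.
\end{proof}

\section{Total duality and trace}\label{sec:total}

We recall the bicategory of~\cite[\S5]{PS}. Its 1-cells from $A$ to $B$ are the objects of $\sC^{A\times B}$, and its units are $U_A=\Delta_!1$. An object $M\in\sC^A$ gives 1-cells $\check M$ from the point to $A$ and $\hat M$ from $A$ to the point. Writing $p_1,p_2$ for the projections of $A\times A$, we have
\[ \check M\odot\hat D=\pi_!(M\otimes D),\qquad \hat D\odot\check 1=p_1^*D,\qquad \check M\odot K=p_{2!}(p_1^*M\otimes K). \]
The object $A$ is \textbf{totally dualizable} if $\check1$ has a right dual. For parametrized spectra over topological spaces, this is Costenoble--Waner duality~\cite{MS}.

Let $X$ be smooth, projective and $\A^1$-connected, and put $A=LX$. Apply Lemma~\ref{lem:purity} to the diagonal $\delta\colon X\to X\times X$. We get $u\colon1\to\theta\cong\Delta_!\omega$, where $\omega=\ell_\sharp S^{TX}$ is invertible. Put $D=\omega^{-1}$ and define
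\[ \epsilon\colon\ \hat D\odot\check1=p_1^*D\xrightarrow{\ \id\otimes u\ }p_1^*D\otimes\Delta_!\omega\cong U_A. \]

\begin{thm}\label{thm:dual}
The map $\epsilon$ is the evaluation of a dual pair $(\check1,\hat D)$.
\end{thm}

\begin{proof}
For $M'\in\SH(X)$, consider the map
\[ n'\colon\pi^*\pi_\sharp M'\cong p_{2\sharp}p_1^*M'\longrightarrow p_{2\sharp}(p_1^*M'\otimes\delta_*1)\cong M'\otimes S^{TX}. \]
The ambidexterity theorem for smooth projective morphisms~\cite[Thm.~6.9]{Hoy17} says that $n'$ induces a bijection $[K,\pi_\sharp M']\cong[\pi^*K,M'\otimes S^{TX}]$ for every $K\in\SH(k)$.

Take $M'=\ell^*M$. By Lemma~\ref{lem:local}(i), applied on $X\times X$, the map $\ell_\sharp n'$ is
\[ n_M\colon\pi^*\pi_!M\cong p_{2!}p_1^*M\xrightarrow{\ u\ }p_{2!}(p_1^*M\otimes\theta). \]
The source and target of $n'$ are local systems, so $n'\cong\ell^*n_M$. Since $\ell^*$ is fully faithful, $n_M$ induces the analogous bijection. Now $\check M\odot\epsilon$ is $n_{M\otimes D}$ followed by an isomorphism. Hence
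\begin{equation}\label{eq:mate}
[K,\check M\odot\hat D]\longrightarrow[K\odot\check1,\check M],\qquad \psi\longmapsto(\id\odot\epsilon)(\psi\odot\id),
\end{equation}
is a bijection for all $K\in\SH(k)$ and $M\in\sC^A$.

Let $\eta\colon1\to\check1\odot\hat D$ correspond to the identity under~\eqref{eq:mate}. This gives one triangle identity. It follows formally that the other triangle composite $e\colon\hat D\to\hat D$ is idempotent and satisfies $\epsilon(e\odot\id)=\epsilon$. The injectivity of~\eqref{eq:mate} then gives $\check M\odot e=\id$ for all $M$. For $M=b_!1$ this says that $b^*e=\id$. By Lemma~\ref{lem:local}(ii), $e$ is an invertible idempotent, and so $e=\id$.
\end{proof}

Given $f\colon A\to A$, put $\gamma=(\id,f)$ and let $\Lambda^fA$ be the pullback of $\Delta$ along $\gamma$. We define $\rho(f)$ to be the total-duality trace of $f$ from~\cite[\S8]{PS}. Written out, it is the composite
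\[ 1\xrightarrow{\ \eta\ }\pi_!D=\pi_!\gamma^*p_1^*D\xrightarrow{\ \epsilon\ }\pi_!\gamma^*\Delta_!1\cong\Sigma^\infty_+\Lambda^fA. \]
By~\cite[Thm.~1.2]{PS}, an augmentation $\Sigma^\infty_+\Lambda^fA\to1$ carries $\rho(f)$ to the trace of $\Sigma^\infty_+f$ in $[1,1]=\GW(k)$. This proves Theorem~\ref{thm:intro-dual}.

\begin{eg}
For $n\ge2$, the $\A^1$-fundamental group of $\PP^n$ is $\Gm$. An endomorphism $f$ given by forms $F$ of degree $d$ acts on it by the $d$th power. So $\pi_0\Lambda^fA$ is the cokernel of the $(d-1)$st power map on $\Gm$. This is where an eigenvalue naturally lives: a fixed point satisfies $F(v)=\lambda v$, and rescaling $v$ changes $\lambda$ by a $(d-1)$st power.
\end{eg}

The same formula defines the trace of a family $f\colon LT\times A\to A$. Let $q$ and $q'$ be the projections to $LT$ and $A$, and put $\gamma=(q',f)$. The \textbf{fiberwise Reidemeister trace} is the following map in $\sC^{LT}$:
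\[ \rho_T(f)\colon\ 1\xrightarrow{\ \eta\ }q_!q'^*D=q_!\gamma^*p_1^*D\xrightarrow{\ \epsilon\ }q_!\gamma^*\Delta_!1. \]

\begin{cor}\label{cor:mate}
The trace $\rho_T(f)$ vanishes if and only if $\gamma^*u\colon1\to\gamma^*\theta$ does.
\end{cor}

\begin{proof}
Regard $M=\gamma^*\theta$ as a 1-cell from $LT$ to $A$. The dual pair gives an isomorphism of groups $[1,M]\cong[1,M\odot\hat D]$, which sends $\psi$ to $(\psi\odot\id)\eta$. By the definition of $\epsilon$, it sends $\gamma^*u$ to $\rho_T(f)$.
\end{proof}

\section{Stable obstructions}\label{sec:obstr}

Keep the notation $Z,Y,U,c$ of \S\ref{sec:spectra}. For a smooth variety $M$ and a map $g\colon LM\to LY$, define
\[ e(g)=g^*u\in[1,g^*\theta]_{\sC^{LM}}\cong[1,\ell^*g^*\theta]_{\SH(M)}. \]

\begin{thm}\label{thm:obstr}
Suppose that $Y$ and $U$ are $\A^1$-connected, that $c\ge3$, and that $\dim M\le2c-3$. Then $g$ lifts to $LU$ if and only if $e(g)=0$.
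\end{thm}

We will use the following results of Morel~\cite[Ch.~5--6]{Morel}, for a pointed motivic space $F$ that is $(m-1)$-connected, where $m\geq1$.
\begin{itemize}
\item If $\pi_mF$ is abelian, then it is isomorphic to $H_m^{\A^1}(F)$.
\item If $m\ge2$, the fiber of $F\to\Omega\Sigma F$ is $(2m-2)$-connected.
\item The $\Gm$-loop space of $F$ is again $(m-1)$-connected.
\end{itemize}
We also use that sections of a strongly $\A^1$-invariant sheaf of groups extend uniquely across closed subsets of codimension at least two~\cite[Lemma~2.8]{Bach}. Finally, we need Gabber's presentation lemma~\cite[Thm.~3.1.1]{CTHK}, in the following form.

\begin{lem}\label{lem:gabber}
Let $w$ be a point of a smooth variety of dimension $d$, lying on a reduced divisor $H$. There are an open neighborhood $W$ of $w$, an open set $V\subset\A^{d-1}$, and an \'etale map $\varphi\colon W\to\A^1_V$ with these properties: $H\cap W$ is finite over $V$, the map $\varphi$ embeds it as a closed subscheme, and it is the full preimage of its image.
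\end{lem}

The part of the next lemma that concerns $\pi_1$ is essentially due to Asok and Doran~\cite[\S4]{AD}. We include a proof because their statement has further connectivity hypotheses. Choose the base point in $U(k)$.

\begin{lem}\label{lem:conn}
Under the hypotheses of Theorem~\ref{thm:obstr}, the fiber $F$ of $LU\to LY$ is $(c-2)$-connected.
\end{lem}

\begin{proof}
Let $G$ be a strongly $\A^1$-invariant sheaf of groups. We claim that restriction of $G$-torsors from $Y$ to $U$ is an equivalence. It is fully faithful, because isomorphisms extend across codimension two. So it suffices to show that a torsor $\tau$ on $U$ is trivial on $W\setminus Z$, for some neighborhood $W$ of a given point of $Z$.

Choose a divisor $H\supset Z$ off which $\tau$ is trivial, and apply Lemma~\ref{lem:gabber}. By Nisnevich gluing, $\tau$ descends to a torsor on $\PP^1_V\setminus Z$ that is trivial off $H$. The image of $Z\cap W$ in $V$ is closed of codimension at least two; let $V^\circ$ be its complement. The restrictions of the torsor to $\A^1\times V^\circ$ and $(\PP^1\setminus0)\times V^\circ$ are pulled back from $V^\circ$. The second is trivial, since it is trivial at $\infty$. Comparing along the section $1$, so is the first. Thus $\tau$ is trivial on $W\setminus Z$ away from codimension two, and the trivialization extends. This proves the claim.

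Pointed maps from a connected space to $BG$ are homomorphisms from $\pi_1$ to $G$. Since both fundamental groups are strongly $\A^1$-invariant, the claim gives $\pi_1LU\cong\pi_1LY$. Hence $F$ is connected, and $\pi_1F$ is abelian, being a quotient of $\pi_2LY$.

Colimits are universal, so $\Sigma F\simeq b^*\cT$. This is $(c-1)$-connected by Lemma~\ref{lem:purity}. Therefore $\tilde H^{\A^1}_j(F)=0$ for $j\le c-2$, and the Hurewicz theorem applies inductively.
\end{proof}

Write $Q=\Omega^\infty\Sigma^\infty$ for stabilization with respect to $\PP^1$.

\begin{lem}\label{lem:stable}
The map $F\to\Omega Q\Sigma F$ has connected target and $(2c-4)$-connected fiber.
\end{lem}

\begin{proof}
By~\cite[Thm.~1]{ABH}, if $W\in O(S^{p,q})$ with $p-q\ge2$ and $q\ge2$, then the fiber of $W\to\Omega^{2,1}\Sigma^{2,1}W$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$. By Lemma~\ref{lem:purity}, we may apply this to $W_j=\Sigma^{2j,j}\Sigma F$ with $(p,q)=(2c+2j,c+j)$. The fiber is then $(2c+2j-2)$-connected.

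The functor $\Omega^{2j,j}$ lowers connectivity by at most $j$. So the spaces $\Omega^{2j,j}W_j$ are $(c-1)$-connected, and the maps between consecutive ones have $(2c-2)$-connected fibers. Their colimit is $Q\Sigma F$. Hence $\Omega\Sigma F\to\Omega Q\Sigma F$ has connected target and $(2c-3)$-connected fiber. The fiber of $F\to\Omega\Sigma F$ is $(2c-4)$-connected, by Lemma~\ref{lem:conn} and Morel's suspension theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstr}]
In $\cH(M)$, put $\mathcal F=\ell^*g^*LU$, and let $\mathcal P$ be the space of paths in $Q(\ell^*g^*\cT)$ between its two given sections. A global section of $\mathcal F$ is a lift of $g$. A global section of $\mathcal P$ is a nullhomotopy of $e(g)$. The pushout defining $\cT$ gives a map $\mathcal F\to\mathcal P$, which proves necessity.

Conversely, choose a global section of $\mathcal P$, and let $\mathcal E$ be the fiber of $\mathcal F\to\mathcal P$ over it. Nisnevich-locally on $M$, the map $g$ is null. Since $Q$ commutes with smooth base change, $\mathcal F\to\mathcal P$ is locally the pullback from $k$ of $F\to\Omega Q\Sigma F$. By Lemma~\ref{lem:stable}, $\mathcal E$ is $(2c-4)$-connected.

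The small Nisnevich $\infty$-topos of $M$ has homotopy dimension at most $\dim M$~\cite[Thm.~3.18]{CM}. That is, every $(\dim M-1)$-connected sheaf on it has a global section. So $\mathcal E$ has one, and therefore so does $\mathcal F$.
\end{proof}

\section{Polynomial homotopies}\label{sec:poly}

\begin{defn}
A \textbf{polynomial chart} of a variety $Y$ is a nonempty open set $V\subset Y$ with morphisms $\sigma\colon V\to\A^N$ and $\phi\colon\A^N\to Y$ whose composite is the inclusion.
\end{defn}

Thus a smooth irreducible quasi-projective variety is polynomially covered when its polynomial charts cover it. This property passes to products. It also passes to a Jouanolou device $\tilde Y\to Y$, chart by chart. Indeed, $\phi^*\tilde Y$ is a vector bundle over $\A^N$, hence a retract of an affine space, and the preimage of $V$ maps into it.

\begin{lem}\label{lem:connected}
A polynomially covered variety is $\A^1$-connected.
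\end{lem}

\begin{proof}
On each chart, the map to $LY$ is homotopic to the constant map at $\phi(0)$. Any two charts share a rational point, since $Y$ is dominated by an affine space and $k$ is infinite. So $Y\to LY$ is locally homotopic to one fixed constant map. The map $Y\to\pi_0LY$ is a surjection of sheaves~\cite[\S2, Cor.~3.22]{MV}.
\end{proof}

The next two results are proved in \S\ref{sec:chart-proofs} and \S\ref{sec:homotopy-proofs}, respectively.

\begin{prop}\label{prop:charts}
The following varieties are polynomially covered.
\begin{enumerate}
\item[(i)] The complement in $\A^N$ of a closed subset of codimension at least two.
\item[(ii)] A smooth projective retract rational variety $X$.
\item[(iii)] The complement of the diagonal in $X\times X$, for $X$ as in (ii) of dimension at least two.
\end{enumerate}
\end{prop}

\begin{eg}
If $Y$ is covered by open sets isomorphic to affine space, then (i) shows that $Y\setminus Z$ is polynomially covered for every closed $Z$ of codimension at least two. This applies to split flag varieties and to smooth projective split toric varieties.
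\end{eg}

\begin{thm}\label{thm:oka}
Let $Y$ be polynomially covered and let $J$ be smooth and affine. Every map $LJ\to LY$ is represented by a morphism $J\to Y$. Two morphisms represent the same homotopy class if and only if they are polynomially homotopic.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:intro-disjoin}]
We have $LJ\simeq LM$, so $e(g)$ is defined. By Lemma~\ref{lem:connected} and Theorem~\ref{thm:obstr}, it vanishes exactly when $g$ lifts to $LU$. By Theorem~\ref{thm:oka} for $U$, such a lift is represented by a morphism $J\to U$. By Theorem~\ref{thm:oka} for $Y$, that morphism is polynomially homotopic to $g$ as a map to $Y$. The converse is immediate.
\end{proof}

\section{Fixed points}\label{sec:fixed}

\begin{proof}[Proof of Theorems~\ref{thm:intro-main} and~\ref{thm:intro-family}]
Take $Y=X\times X$ with $Z$ the diagonal, and take $M=T\times X$. Then $c=n$ and $\dim M\le2n-3$. By Proposition~\ref{prop:charts}, Theorem~\ref{thm:intro-disjoin} applies to $g=(\nu,f)$. By Corollary~\ref{cor:mate}, $e(g)=0$ if and only if $\rho_T(f)=0$. This proves Theorem~\ref{thm:intro-family}. When $T$ is a point, it gives the equivalence of (i) and (ii) in Theorem~\ref{thm:intro-main}.

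Clearly (iii) implies (ii). Conversely, let $X=G/P$ and let $(\nu_t,f_t)$ be a homotopy as in (ii). Pulling back $G\to G/P$ along $\nu_t$ gives a Zariski-locally trivial $P$-torsor on $J\times\A^1$. Over an affine base, $P$-torsors correspond to torsors under a Levi subgroup. Locally trivial torsors under a split reductive group are homotopy invariant on smooth affine schemes~\cite[\S3.3]{AHW2}. So our torsor is isomorphic to the pullback of its restriction to $t=0$, by an isomorphism that is the identity there.

This isomorphism is left multiplication by some $a_t\in G(J\times\A^1)$ with $a_0=1$ and $\nu_t=a_t\nu$. Then $a_t^{-1}f_t$ is the homotopy required in (iii).
\end{proof}

For the identity map, we obtain an analogue of Hopf's theorem on manifolds of Euler characteristic zero.

\begin{cor}\label{cor:hopf}
For $X$ as in Theorem~\ref{thm:intro-main}, the map $(\nu,\nu)$ can be moved off the diagonal by a polynomial homotopy if and only if $\chi(X)=0$ in $\GW(k)$.
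\end{cor}

\begin{proof}
By the statement about the zero section in Lemma~\ref{lem:purity}, the map $\Delta^*u$ factors through the unit $\omega\to\Delta^*\Delta_!\omega$. Hence $\Delta^*\epsilon$ factors through $1\to\Delta^*\Delta_!1$. So $\rho(\id)$ is the image of a class $x\in[1,\Sigma^\infty_+A]$ under the inclusion of constant loops.

The augmentation carries $\rho(\id)$ to $\chi(X)$. On constant loops it is the projection $\Sigma^\infty_+A\to1$, by~\cite[Thm.~1.1]{PS} applied to the identity of the unit object. Since $A$ is connected, Morel's connectivity theorem shows that this projection is bijective on $[1,-]$. Thus $\chi(X)=0$ implies $x=0$, and so $\rho(\id)=0$. The converse follows by applying the augmentation.
\end{proof}

\begin{eg}\label{eg:quartic}
Let $k=\mathbb{C}$, and let $X$ be the blow-up of $\PP^3$ along a smooth quartic curve in the plane $H=\{x_3=0\}$. The curve has genus three, so $\chi(X)=4-4=0$. The matrix $\operatorname{diag}(1,1,1,\lambda)$ induces an automorphism $f_\lambda$ of $X$, which is continuously homotopic to the identity. Its Lefschetz number is therefore zero. Since $X(\mathbb{C})$ is simply connected, $f_\lambda$ is continuously homotopic to a map without fixed points.

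By Corollary~\ref{cor:hopf}, the graph of $f_1$ can be moved off the diagonal polynomially. We claim that this is impossible for $\lambda\ne1$, so that $\rho(f_\lambda)\neq0$.

Let $\mathcal L$ be the pullback of $\mathcal O(-1)$ to $X$. Let $Y'\to X\times X$ be the $\Gm$-torsor of isomorphisms $\mathcal L_x\cong\mathcal L_y$. Over the diagonal it is $Z'=X\times\Gm$. Pushing forward the coordinate $z$ of $\Gm$ gives a motivic cohomology class $\alpha\in H^{7,4}(Y',\mathbb{Z})$ that vanishes off $Z'$. Our matrix lifts the graph of $f_\lambda$ to a map $\gamma'\colon X\to Y'$. Any polynomial homotopy of the graph lifts to a homotopy of $\gamma'\nu$, by homotopy invariance of line bundles and units. So if the graph could be moved off the diagonal, we would have $\gamma'^*\alpha=0$.

On the other hand, $\gamma'^*\alpha$ is the pushforward of the product of $z$ with the localized intersection class on the fixed scheme $\gamma'^{-1}(Z')$. This scheme is smooth. It consists of components lying over $H$, on which $z=1$, and the transverse fixed point $[0:0:0:1]$, at which $z=\lambda$. Hence $\gamma'^*\alpha$ pushes forward to $\lambda\in H^{1,1}(\mathbb{C},\mathbb{Z})=\mathbb{C}^\times$, and is nonzero.
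\end{eg}

\section{Proofs for polynomial charts}\label{sec:chart-proofs}

All rings from now on are $k$-algebras, and $R_c$ denotes the localization at an element $c$. We start with two ways of clearing denominators. The first is Quillen's~\cite{Quillen}.

\begin{lem}\label{lem:dilate}
Let $Y$ be an affine variety, and let $z=(z_1,\dots,z_r)$ be variables. Suppose that $h\in Y(R_c[z])$ and that $h(0)$ is the image of $a\in Y(R)$. For $M\gg0$, the point $h(c^Mz)$ is the image of some $h'\in Y(R[z])$ with $h'(0)=a$ and $h'\equiv a\pmod c$.
\end{lem}

\begin{proof}
Embed $Y$ in an affine space. One substitution $z\mapsto c^Mz$ lets us lift the coordinates of $h$ to $R[z]$, with constant term $a$. The equations of $Y$ then hold up to polynomials whose constant terms vanish and whose other coefficients are killed by a power of $c$. A second substitution removes these.
\end{proof}

\begin{lem}\label{lem:patch}
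Let $R\to S$ be flat, and let $f\in R$ be a non-zero-divisor with $R/f\cong S/f$. Given $\xi\in S_f^r$, there are $\xi_M\in R_f^r$ with $\xi-\xi_M\in f^MS^r$. The ring
\[ C=\{F\in R_f[z]: F(\xi)\in S\} \]
is the increasing union of the polynomial rings $R[(z-\xi_M)/f^M]$.
\end{lem}

\begin{proof}
By flatness, $f$ is a non-zero-divisor in $S$ and $R/f^M\cong S/f^M$. Hence $S_f=R_f+f^MS$ and $R=R_f\times_{S_f}S$. The first identity gives $\xi_M$. The second shows that $\xi_{M+1}-\xi_M\in f^MR^r$, so the rings increase. They clearly lie in $C$.

Let $F\in C$, and write $\xi=\xi_M+f^M\eta$. By Taylor expansion at $\xi$, the polynomial
\[ F(\xi_M+f^Mz')=F\bigl(\xi+f^M(z'-\eta)\bigr) \]
has coefficients in $S$ for large $M$. Its coefficients also lie in $R_f$, and hence in $R$.
\end{proof}

We say that $h\in Y(R[t])$ has \textbf{rational origin} if $h(t)=G(\beta,t)$ for some morphism $G\colon N\times\A^1\to Y$ and some $\beta\in N(R)$, where $N$ is a principal open subset of an affine space over $k$.

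\begin{lem}\label{lem:lindel}
Let $Y$ be affine, and let $S$ be a local ring of a smooth variety, with fraction field $K$. Suppose that $h\in Y(S[t])$ has the form $\Phi(\xi,t)$, where $\Phi\colon\A^r\times\A^1\to Y$ is a morphism and $\xi\in K^r$. Then $h$ has rational origin.
\end{lem}

\begin{proof}
We may assume that $\xi\notin S^r$. Apply Lemma~\ref{lem:gabber} to the reduced polar divisor of $\xi$. This gives a local ring $R$ of an affine space, a flat map $R\to S$, and an element $f\in R$, with $R/f\cong S/f$ and $\xi\in S_f^r$.

The coefficients of $\Phi(z,t)$ with respect to $t$ lie in the ring $C$ of Lemma~\ref{lem:patch}. So $\Phi(\xi_M+f^Mz,t)$ belongs to $Y(R[z,t])$ for large $M$. Its image under $z\mapsto(\xi-\xi_M)/f^M$ is $h$. It involves only finitely many denominators from $R$.
\end{proof}

Part (i) below uses Winkelmann's shears~\cite{Wink}. The local retractions in part (ii) are a form of Banecki's theorem~\cite{Ban}, which we need at nonrational points as well.

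\begin{proof}[Proof of Proposition~\ref{prop:charts}]
(i) Let $B\subset\A^N$ have codimension at least two, and let $x\notin B$ be a closed point. Consider the directions of the lines that join a geometric point over $x$ to the projective closure of $B$. They lie in a proper closed subset of $\PP^{N-1}$. Choose linear coordinates whose basis vectors $v_1,\dots,v_N$ avoid it.

Projection along $v_i$ is then finite on $B$ and separates $x$ from $B$. So there is a polynomial $q_i$, independent of the $i$th coordinate, that vanishes on $B$ but not at $x$. The automorphisms $e_i(\lambda)\colon y\mapsto y+\lambda q_i(y)v_i$ fix $B$ pointwise. For a rational point $a\notin B$, define
\[ \phi\colon\A^N\to\A^N\setminus B,\qquad\phi(\lambda)=e_N(\lambda_N)\cdots e_1(\lambda_1)a. \]
This map has the rational section
\[ \lambda_i=(y_i-a_i)/q_i(y_1,\dots,y_{i-1},a_i,\dots,a_N). \]
At $y=x$, each denominator is a nonzero polynomial in $a$. So for general $a$ the section is defined at $x$.

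(ii) Suppose that the inclusion of an open set $V\subset X$ factors through an open subset of $\A^N$. Since $X$ is projective, the second map extends to the complement of a closed set of codimension at least two. By (i), $V$ is covered by polynomial charts of $X$.

In particular, $X$ has at least one chart, and so does a Jouanolou device $\tilde X$. Let $S$ be any local ring of $\tilde X$. The tautological point of $\tilde X(S)$ has the form $\phi(\xi)$, with $\xi$ defined over the function field. Apply Lemma~\ref{lem:lindel} to the constant homotopy at this point. It follows that every point of $\tilde X$ has a neighborhood whose inclusion factors through an open subset of an affine space. The same holds for $X$, since $\tilde X\to X$ has local sections. Now apply the previous paragraph.

(iii) Take two charts of $X$, with maps $\phi_1$ and $\phi_2$. Each $\phi_i$ is dominant, so it is flat over some dense open set $V_i\subset X$. Let $B$ be the preimage of the diagonal under $\phi_1\times\phi_2$. Where $\phi_1$ lands in $V_2$, or $\phi_2$ lands in $V_1$, the set $B$ has codimension $\dim X\geq2$. The remaining locus is a product of two proper closed subsets. So $B$ has codimension at least two. The product chart, with the diagonal removed, factors through the complement of $B$, and (i) applies.
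\end{proof}

\section{Proofs for polynomial homotopies}\label{sec:homotopy-proofs}

In proving Theorem~\ref{thm:oka} we may replace $Y$ by a Jouanolou device. This does not change $LY$, and every morphism from an affine scheme lifts to it. So from now on $Y$ is affine and polynomially covered. We take its charts to be principal open sets $Y_c$.

The aim is a homotopy extension property for smooth closed subschemes of affine schemes. The first step is a substitute for a tubular neighborhood of the diagonal.

\begin{lem}\label{lem:tubular}
There is a morphism $s\colon Y\times\A^r\to Y$, with $s(y,0)=y$, that has the following property. Let $R$ be noetherian, and let $I$ be an ideal in its Jacobson radical. If $a,b\in Y(R)$ are congruent modulo $I$, then $s(a,\xi)=b$ for some $\xi$ with entries in $I$.
\end{lem}

\begin{proof}
Cover $Y$ by charts $(Y_{c_i},\sigma_i,\phi_i)$, for $1\le i\le l$. By Lemma~\ref{lem:dilate}, for some $M$ the formulas
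\[ s_i(y,z)=\phi_i\bigl(\sigma_i(y)+c_i(y)^Mz\bigr) \]
define morphisms on all of $Y\times\A^{N_i}$, with $s_i(y,0)=y$. Let $s$ apply $s_1,\dots,s_l$ in turn, with independent parameters.

Fix $R$, $I$, $b$ and $i$, and put $c=c_i(b)$. We claim that for $E\gg0$, every $a\equiv b\pmod{c^EI}$ satisfies $s_i(a,\xi)=b$ for some $\xi$ with entries in $I$. Indeed, $c_i(a)$ is the product of $c$ and a unit congruent to $1$ modulo $c^{E-1}I$. Clearing the denominators of $\sigma_i$, we find $\xi$ with entries in $c^{E-d}I$ such that
\[ \sigma_i(a)+c_i(a)^M\xi=\sigma_i(b)\quad\text{over }R_c. \]
Here $d$ depends only on the chart and on $M$. Then $s_i(a,\xi)$ and $b$ agree over $R_c$ and modulo $c^{E-d}$. Since $R$ is noetherian, $R\to R_c\times R/c^{E-d}$ is injective for large $E$. This proves the claim.

Now let $\mathfrak c_i=(c_i(b),\dots,c_l(b))$, so that $\mathfrak c_1=R$ and $\mathfrak c_{l+1}=0$. Given $e\geq1$, apply the claim in $R/\mathfrak c_{i+1}^eI$. We obtain an $e'$ with this property: if $a\equiv b$ modulo $\mathfrak c_i^{e'}I$, then $s_i(a,\xi)\equiv b$ modulo $\mathfrak c_{i+1}^eI$ for some $\xi$ with entries in $I$. Choose these exponents in descending order of $i$, and then apply $s_1,\dots,s_l$.
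\end{proof}

It follows that the initial value of a homotopy can be changed away from a closed subscheme.

\begin{lem}\label{lem:initial}
Let $W$ be a closed subscheme of an affine scheme $N$ of finite type. Let $H\colon N\times\A^1\to Y$ and $a\colon N\to Y$ be morphisms, with $a=H_0$ on $W$. Then there is $H'\colon N\times\A^1\to Y$ with $H'_0=a$ and with $H'=H$ on $W\times\A^1$.
\end{lem}

\begin{proof}
Write $N=\Spec R$, and let $I$ be the ideal of $W$. Apply Lemma~\ref{lem:tubular} to $(1+I)^{-1}R$. This gives $c\in1+I$, and $\xi$ with entries in $IR_c$, such that $s(H_0,\xi)=a$ over $R_c$. By Lemma~\ref{lem:dilate}, the homotopy $s(H_{c^Mt},\xi)$ extends over $R$, with initial value $a$. On $W$ we have $c=1$ and $\xi=0$.
\end{proof}

We call $h\in Y(R[t])$ \textbf{universal} if
\[ h(t)=s(h(0),\xi,t) \]
for some $\xi\in R^r$ and some morphism $s\colon Y\times\A^r\times\A^1\to Y$ with $s(y,z,0)=y$.

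\begin{lem}\label{lem:universal}
A homotopy of rational origin is universal.
\end{lem}

\begin{proof}
Let $h(t)=G(\beta,t)$, with $G\colon N\times\A^1\to Y$ and $N=\{g\neq0\}\subset\A^m$. Apply Lemma~\ref{lem:initial} to the graph of $G_0$ in $Y\times N$. We get $G'\colon Y\times N\times\A^1\to Y$ with
\[ G'(y,x,0)=y,\qquad G'(G_0(x),x,t)=G(x,t). \]
By Lemma~\ref{lem:dilate}, $s(y,x,\lambda,t)=G'(y,x,g(x)^M\lambda t)$ extends to all $x\in\A^m$. Take $\xi=(\beta,g(\beta)^{-M})$.
\end{proof}

\begin{lem}\label{lem:field}
If $K$ is a finitely generated field over $k$, then every $h\in Y(K[t])$ has rational origin.
\end{lem}

\begin{proof}
Write $K=F[x]/(q)$, with $F$ purely transcendental over $k$, and put $O=F[x]_{(q)}$. This is a localization of a polynomial ring over $k$, so it suffices to lift $h$ to $Y(O[t])$. Choose a chart $(Y_c,\sigma,\phi)$ with $c(h)\ne0$. Let $p\in K[t]$ be squarefree, with the same zeros as $c(h)$. If $p$ is constant, we simply lift the polynomials $\sigma(h)$. Otherwise, write $K'=K[t]/(p)=\prod K_j$ as a product of fields.

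We first lift $p$ to a polynomial $P\in O[t]$ for which $O[t]/(P)\to K'$ has an $F$-algebra section. The ring $O\otimes_FK_j$ is a semilocal principal ideal domain. Let $O_j$ be its localization at the kernel of $O\otimes_FK_j\to K_j$. Then $O_j$ contains $K_j$, and $O_j/q=K_j$. Choose $t_j\in O_j$ that reduces to the class of $t$ and has a pole at every other maximal ideal of $O\otimes_FK_j$. It defines a finite map $\Spec(O\otimes_FK_j)\to\PP^1_O$, under which the preimage of $\A^1_O$ is $\Spec O_j$.

Hence $t\mapsto(t_j)$ makes $O'=\prod O_j$ finite over $O[t]$. The map $O[t]\to O'$ is surjective modulo $q$, and every maximal ideal of $O'$ contains $q$. So it is surjective, by Nakayama's lemma. Its kernel is an intersection of height one primes in a factorial ring, so it is generated by one polynomial $P$. Since $O'/q=K'$, we may rescale $P$ so that it reduces to $p$. The section is the inclusion $K'\subset O'$.

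Let $S$ be the $P$-adic completion of $O[t]$. Make $K[t]$ and $S$ into $F[w]$-algebras by $w\mapsto p$ and $w\mapsto P$. The first is \'etale along $p=0$. So $K[t]\to K'\to S/P$ lifts uniquely to an $F[w]$-algebra map $\iota\colon K[t]\to S$. By uniqueness of such lifts, the reduction of $\iota$ modulo $q$ is the canonical map from $K[t]$ to its $p$-adic completion.

We have $\sigma(h)\in K[t]_p^N$. Its image $\xi\in S_P^N$ under $\iota$ satisfies $\phi(\xi)=\iota(h)\in Y(S)$. By Lemma~\ref{lem:patch}, for large $M$ we have
\[ G(z)=\phi(\xi_M+P^Mz)\in Y(O[t][z]). \]
Let $\bar\xi_M\in K[t]_p^N$ be the reduction of $\xi_M$ modulo $q$. Then $\zeta=(\sigma(h)-\bar\xi_M)/p^M$ has no poles along $p=0$, so it lies in $K[t]^N$. If $\tilde\zeta\in O[t]^N$ lifts $\zeta$, then $G(\tilde\zeta)$ lifts $h$.
\end{proof}

\begin{prop}\label{prop:universal}
If $R$ is a smooth $k$-algebra, then every $h\in Y(R[t])$ is universal.
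\end{prop}

\begin{proof}
Let $K$ be the fraction field of a local ring of $R$. Over $K$, the homotopy $h$ is universal by Lemmas~\ref{lem:field} and~\ref{lem:universal}, and $h(0)$ lies in a chart. So $h$ has the form $\Phi(\xi,t)$ required in Lemma~\ref{lem:lindel}. Thus $h$ has rational origin over each local ring of $R$. It follows that this holds over finitely many rings $R_{g_i}$, where the $g_i$ generate the unit ideal.

Introduce a new variable $x$. The homotopy $t\mapsto h(x+t)$ has rational origin over $R_{g_i}[x]$, so it is universal there. We can therefore write
\[ h(x+t)=s_i\bigl(h(x),\xi_i(x)/g_i^d,t\bigr),\qquad\xi_i(x)\in R[x]^r. \]
By Lemma~\ref{lem:dilate}, for large $M$ the formula $s_i(y,z/w^d,w^Mt)$ extends to a morphism $s_i'(y,z,w,t)$ that equals $y$ when $t=0$ or $w=0$. Hence
\[ h(x+g_i^Mt)=s_i'(h(x),\xi_i(x),g_i,t) \]
holds after inverting $g_i$ and also modulo $g_i$. Since $R$ is reduced, it holds over $R[x,t]$.

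Write $1=\sum\lambda_ig_i^M$, and put $t_i=t\sum_{j\le i}\lambda_jg_j^M$. Then
\[ h(t_i)=s_i'\bigl(h(t_{i-1}),\xi_i(t_{i-1}),g_i,\lambda_it\bigr). \]
Composing these formulas expresses $h(t)$ as a morphism evaluated at $h(0)$, at $t$, and at finitely many elements of $R$. That morphism is the projection to $Y$ when $t=0$.
\end{proof}

Let $\Sing Y(R)$ denote the simplicial set $Y(R\otimes\mathcal O(\Delta^\bullet))$, where $\Delta^n$ is the algebraic $n$-simplex.

\begin{cor}\label{cor:kan}
Let $R'\to R$ be a surjection of finitely generated $k$-algebras, with $R$ smooth. Then $\Sing Y(R')\to\Sing Y(R)$ is a Kan fibration. In particular, taking $R=0$, the simplicial set $\Sing Y(R')$ is a Kan complex.
\end{cor}

\begin{proof}
Write $W=\Spec R$ and $N=\Spec R'$. A homotopy on $W$ extends to $N$ with any prescribed extension of its initial value. To see this, write it in universal form and lift the parameters $\xi$.

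Identify a horn in $\Delta^n$ with the union of the coordinate hyperplanes in $\A^n$. We are given $h\colon W\times\A^n\to Y$, together with compatible maps $a_i\colon N\times\{x_i=0\}\to Y$. Starting at the origin and extending one variable at a time, we obtain some extension $H\colon N\times\A^n\to Y$ of $h$.

We correct its faces in order. At stage $i$, apply Lemma~\ref{lem:initial} with homotopy variable $x_i$. The closed subscheme of $N\times\{x_i=0\}$ is the scheme-theoretic union of $W\times\{x_i=0\}$ and the $N\times\{x_i=x_j=0\}$ for $j<i$. This makes the $i$th face equal to $a_i$, and changes neither $h$ nor the earlier faces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oka}]
By~\cite[Prop.~2.1.3]{AHW2}, the map $\Sing Y(J)\to LY(J)$ is an equivalence for every smooth affine $J$, provided that $\Sing Y$ satisfies affine Nisnevich excision. This means that it takes the empty scheme to a point, which is clear, and that
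\[ \Sing Y(R)\longrightarrow\Sing Y(R_f)\times^h_{\Sing Y(S_f)}\Sing Y(S) \]
is an equivalence whenever $R\to S$ is an \'etale map of smooth algebras with $R/f\cong S/f$; see~\cite[\S2.1]{AHW1}. We may assume that $R$ is a domain and that $f\ne0$.

Choose generators $\xi\in S^r$ of $S$ over $R$. They give a surjection $R_f[z]\to S_f$. Since $\Sing Y$ is $\A^1$-invariant, we may replace $R_f$ by $R_f[z]$ in the homotopy pullback. By Corollary~\ref{cor:kan}, it is then an ordinary pullback. As $Y$ is affine, this pullback is $\Sing Y(C)$, where $C=R_f[z]\times_{S_f}S$.

By Lemma~\ref{lem:patch}, $C$ is an increasing union of polynomial rings over $R$. The functor $\Sing Y$ commutes with such unions, so $\Sing Y(R)\to\Sing Y(C)$ is an equivalence. This proves excision.

Thus homotopy classes of maps $LJ\to LY$ are the components of $\Sing Y(J)$. This is a Kan complex, so any two vertices in the same component are joined by a single edge, which is a polynomial homotopy.
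\end{proof}

\end{document}
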